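# Every orthonormal system has a convergence subsystem of quasi-polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every orthonormal system $(f_n)$ has a subsystem $(f_{n_k})$ in which every square-summable series converges almost everywhere. In 1985 Kashin asked for the smallest universal growth rate of $n_k$. Karagulyan showed that exponential growth suffices, and Bareladze showed that $o(k\log k)$ does not. We prove that one can always take $n_k\le\exp\big(C(\log k\,\log\log k)^2\big)$, and that no bound of the form $k^{1+o(1)}$ is possible. For systems bounded in some $L^q$, $q>2$, we determine the admissible growth rates exactly.

## 1. Introduction

Let $(f_n)_{n\ge1}$ be an orthonormal system (ONS) on a probability space $(\Omega,\mu)$. A basic question about lacunary series is how dense a subsystem can be if it is to behave like a sequence of independent functions.

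For equivalence in distribution to the Rademacher system, the answer is logarithmic. Astashkin [1] showed that $N$ uniformly bounded orthonormal functions contain $c\log N$ with this property, and that this order is sharp. We show that almost everywhere convergence can be obtained at far higher density, with no boundedness assumption.

A sequence $(\varphi_k)$ is a *convergence system* if $\sum a_k\varphi_k$ converges a.e. whenever $\sum a_k^2<\infty$. Call a sequence $(R_k)$ *admissible* if every ONS has a convergence subsystem $(f_{n_k})$, $n_1<n_2<\cdots$, with $n_k\le R_k$ for all large $k$.

**Previous results.** A summary of the history is given in [2].

- Marcinkiewicz and Menshov proved that every ONS has a convergence subsystem.
- Kashin [7], answering a question of Bennett, proved that admissible sequences exist. He posed the problem of finding their minimal growth, with $R_k=k^{1+\varepsilon}$ as the expected answer.
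- Karagulyan [6] proved that $R_k=\lambda^k$, $\lambda>1$, is admissible.
- Bareladze [2] proved that no sequence $R_k=o(k\log k)$ is admissible.

To my knowledge, the last two are the best known bounds for general systems. The dense lacunary subsystems given by the theorems of Bourgain [3], Talagrand [14] and Kashin–Limonova [8] require uniform bounds on the functions in a norm stronger than $L^2$.

Our main result replaces the exponential bound by a quasi-polynomial one.

**Theorem 1.** *There is an absolute constant $C$ such that every ONS has a subsystem $(f_{n_k})$, $n_1<n_2<\cdots$, with*
$$n_k\le \exp\big(C(\log k)^2(\log\log k)^2\big)\qquad(k\ge16)$$
*and*
$$\Big\|\sup_m\Big|\sum_{k\le m}a_kf_{n_k}\Big|\Big\|_{L^1}\le C\|a\|_2\qquad(a\in\ell^2).\tag{1}$$
*In particular, $(f_{n_k})$ is a convergence system.*

The next result raises the lower bound to the rate Kashin proposed.

**Theorem 2.** *If $\liminf_k\log R_k/\log k\le1$, then some rearrangement of the Walsh system has no convergence subsystem with $n_k\le R_k$ for all large $k$.*

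We also prove the following complement. Its counterpart for finite systems follows from [3, 14].

**Theorem 3.** *If an ONS satisfies $\sup_n\|f_n\|_q<\infty$ for some $q>2$, then for every $\varepsilon>0$ it has a convergence subsystem with $n_k=O(k^{1+\varepsilon})$.*

Thus, within the class of uniformly bounded systems, or of $L^q$-bounded systems, $(R_k)$ is admissible if and only if $\liminf\log R_k/\log k>1$. Whether $k^{1+\varepsilon}$, or any polynomial, is admissible for all systems is not settled here.

**Idea of the proof of Theorem 1.** We select functions at random and consider the worst coefficients for the selection. We then reveal the terms of this worst series roughly in order of decreasing coefficient. An entropy count shows that most terms are unpredictable when they are revealed. By orthogonality, they are then nearly martingale differences *with respect to the randomness of the selection*.

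This martingale runs in the wrong order. Section 2 shows that the order does not matter if the conditional variances are close, in relative entropy, to a profile known in advance. Section 3 constructs a sampling distribution that guarantees this.

Random selection and the ordering of coefficients by size go back to [3]. The entropy count is in the spirit of coding arguments such as [13].

**Conventions.** Functions are real-valued. A complex ONS gives a real ONS $\sqrt2(\operatorname{Re}f_n,\operatorname{Im}f_n)$ on two copies of $\Omega$, so the complex case follows. The letter $C$ denotes absolute constants. We put
$$K_j=2^{2^j}\quad(j\ge1),\qquad\text{so that}\qquad \sum_jK_j^{-1}\le1,\qquad \prod_{i\le j}K_i\le K_j^2 .$$

## 2. A maximal inequality for a martingale summed out of order

We work on a finite probability space with a filtration $\mathcal G_1\subset\mathcal G_2\subset\cdots$. The index $t$ takes finitely many values. Write $\mathbb E_t=\mathbb E(\cdot\mid\mathcal G_t)$, and put $\widehat{y_t}=y_t-\mathbb E_ty_t$ for a $\mathcal G_{t+1}$-measurable variable $y_t$.

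We use two standard inequalities for martingale differences $d_t$. First, if they take values in a space $L^r$ with $2\le r<\infty$, then (see [12])
$$\mathbb E\Big\|\sum d_t\Big\|_r^2\le(r-1)\sum\mathbb E\|d_t\|_r^2.\tag{2}$$
Taking $r=2+\log N$ gives the same inequality in $\ell_\infty^N$ with constant $C\log(2N)$.

Second, for real $d_t$ the Burkholder–Rosenthal inequality [4] states that
$$\mathbb E\Big(\sum d_t\Big)^4\le C\,\mathbb E\Big(\sum\mathbb E_td_t^2\Big)^2+C\,\mathbb E\sum d_t^4.$$
Hence, for a constant $\tau$ and a random variable $\sigma$,
$$|d_t|\le4\tau,\quad\sum\mathbb E_td_t^2\le\sigma\le\tau^2\quad\Longrightarrow\quad\mathbb E\Big(\sum d_t\Big)^4\le C\tau^2\,\mathbb E\sigma.\tag{3}$$

For $\rho\ge0$, let $i(\rho)$ be the least $i\ge1$ with $\rho\le K_i$, and set
$$\psi(\rho)=i(\rho)^2\,2^{i(\rho)}\rho .$$
For large $\rho$, this is comparable to $\rho\log\rho\,(\log\log\rho)^2$.

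**Lemma 4.** *Let $y_t$ be $\mathcal G_{t+1}$-measurable, and let $\alpha_t,\ell_t,\rho_t\ge0$ be $\mathcal G_t$-measurable, with $\mathbb E_ty_t^2\le\rho_t\ell_t$. Suppose that the intervals $I_t=(\alpha_t,\alpha_t+\ell_t]$ are pairwise disjoint and contained in $(0,T]$, where $T\ge0$ is a random variable. Put*
$$M=\sup_{r>0}\Big|\sum_{t:\,I_t\subset(0,r]}\widehat{y_t}\Big|.$$
*Then, for all $\lambda>0$,*
$$\mathbb P(M>\lambda)\le \frac C{\lambda^{2}}\Big(\mathbb ET+\mathbb E\sum_t\ell_t\psi(\rho_t)\Big).$$

*Proof.* Dividing $y_t$ by $\lambda$ and all lengths by $\lambda^2$, we may take $\lambda=1$. Replace $y_t$ and $\ell_t$ by $0$ on the $\mathcal G_t$-measurable event $\{I_t\not\subset(0,1]\}$. This changes nothing unless $T>1$, which has probability at most $\mathbb ET$. So we may assume that $I_t\subset(0,1]$, and it suffices to prove
$$\mathbb P(M>1)\le CW,\qquad W=\mathbb E\sum_t\ell_t\psi(\rho_t).$$

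Split the terms according to the value of $i(\rho_t)$, which is $\mathcal G_t$-measurable. Let $M_i$ be the maximal function of the terms with $i(\rho_t)=i$, and let
$$V_i=\mathbb E\sum_t\rho_t\ell_t\mathbf 1_{\{i(\rho_t)=i\}}.$$
Then $M\le\sum M_i$ and $W=\sum i^22^iV_i$. We claim that
$$M_i\le M_i'+M_i'',\qquad\|M_i'\|_2\le C(2^iV_i)^{1/2},\qquad\|M_i''\|_4\le CK_i^{-1}V_i^{1/4}.\tag{4}$$
Given (4), Cauchy–Schwarz yields $\|\sum M_i'\|_2\le CW^{1/2}$. Also $\|\sum M_i''\|_4\le CW^{1/4}$. Chebyshev's inequality then finishes the proof.

We prove (4) by chaining with truncation, as in Ossiander [11]. Fix $i$, and set $y_t$ and $\ell_t$ to zero whenever $i(\rho_t)\ne i$. For an interval $\Delta$ put
$$\theta_t(\Delta)=|I_t\cap\Delta|/\ell_t,\qquad\sigma(\Delta)=\sum_t\theta_t(\Delta)\rho_t\ell_t,$$
with $\theta_t=0$ if $\ell_t=0$. Let $\mathcal D_n$ be the family of left-open dyadic subintervals of $(0,1]$ of length $2^{-n}$, and let $\tau_n=(K_i2^{-n})^{1/2}$. Since the $I_t$ are disjoint,
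$$\sigma(\Delta)\le\tau_n^2\quad(\Delta\in\mathcal D_n),\qquad\sum_{\Delta\in\mathcal D_n}\mathbb E\sigma(\Delta)=V_i.\tag{5}$$

Let $n_0=5\cdot2^i$, so that $2^{n_0}=K_i^5$ and $\tau_{n_0}=K_i^{-2}$. Define
$$y_t^{(n)}=y_t\mathbf 1_{\{|y_t|\le\tau_n\}},\qquad z_t^{(n_0)}=y_t-y_t^{(n_0)},\qquad z_t^{(n)}=y_t^{(n-1)}-y_t^{(n)}\quad(n>n_0).$$
For $r\in(0,1]$, let $r_n=2^{-n}\lfloor2^nr\rfloor$. Telescoping the quantities $\theta_t((r_n,r])\,\widehat{y_t^{(n)}}$, which tend to $0$, gives
$$\theta_t((0,r])\,\widehat{y_t}=\theta_t((0,r_{n_0}])\,\widehat{y_t}+\sum_{n>n_0}\theta_t((r_{n-1},r_n])\,\widehat{y_t^{(n-1)}}+\sum_{n\ge n_0}\theta_t((r_n,r])\,\widehat{z_t^{(n)}}.\tag{6}$$

For $\Delta\in\mathcal D_n$, define the martingale sums
$$U_n(\Delta)=\sum_t\theta_t(\Delta)\,\widehat{y_t^{(n-1)}},\qquad Z_n(\Delta)=\sum_t\theta_t(\Delta)\big(|z_t^{(n)}|-\mathbb E_t|z_t^{(n)}|\big).$$
The interval $(r_{n-1},r_n]$ is empty or belongs to $\mathcal D_n$. The interval $(r_n,r]$ lies in some $\Delta\in\mathcal D_n$. For this $\Delta$, the bound $|z_t^{(n)}|\le y_t^2/\tau_n$ gives
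$$\Big|\sum_t\theta_t((r_n,r])\,\widehat{z_t^{(n)}}\Big|\le\sum_t\theta_t(\Delta)\big(|z_t^{(n)}|+\mathbb E_t|z_t^{(n)}|\big)\le|Z_n(\Delta)|+\frac{2\sigma(\Delta)}{\tau_n}.$$

In the definition of $M_i$ it suffices to let $r$ range over the right endpoints of the nonempty $I_t$. At such points every $\theta_t((0,r])$ is $0$ or $1$. Summing (6) over $t$ therefore gives $M_i\le M_i'+M_i''$, where
$$M_i'=\max_{0\le k\le2^{n_0}}\Big|\sum_t\theta_t((0,k2^{-n_0}])\,\widehat{y_t}\Big|+\max_{\Delta\in\mathcal D_{n_0}}\Big(|Z_{n_0}(\Delta)|+\frac{2\sigma(\Delta)}{\tau_{n_0}}\Big),$$
$$M_i''=\sum_{n>n_0}\max_{\Delta\in\mathcal D_n}\Big(|U_n(\Delta)|+|Z_n(\Delta)|+\frac{2\sigma(\Delta)}{\tau_n}\Big).$$

The first maximum in $M_i'$ has second moment at most $C2^iV_i$, by the $\ell_\infty^N$ form of (2). For the second, use $\mathbb EZ_{n_0}(\Delta)^2\le\mathbb E\sigma(\Delta)$ and $(\sigma(\Delta)/\tau_{n_0})^2\le\sigma(\Delta)$. Summing over $\Delta$ bounds its second moment by $CV_i$.

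For $n>n_0$, (3) and (5) show that each of $U_n(\Delta)$, $Z_n(\Delta)$ and $\sigma(\Delta)/\tau_n$ has fourth moment at most $C\tau_n^2\,\mathbb E\sigma(\Delta)$. Summing over $\Delta$, we obtain
$$\|M_i''\|_4\le C\sum_{n>n_0}\tau_n^{1/2}V_i^{1/4}\le CK_i^{-1}V_i^{1/4}.$$
This proves (4). ∎

## 3. The sampling distribution

For probability vectors $p,\nu$, write $D(p\|\nu)=\sum_n p(n)\log(p(n)/\nu(n))$. Put
$$h(\rho)=\rho\log\rho-\rho+1\ge0.$$
The next lemma produces a distribution with no large atoms that satisfies a strong data-processing inequality.

**Lemma 5.** *Let $|\Lambda|=N\ge2$ and $H>0$. Let $w_n$, $n\in\Lambda$, be functions with $0\le w_n\le H$ and $\int w_n\,d\mu\le1$. For a probability vector $p$ on $\Lambda$, put $u_p=1+\sum_np(n)w_n$. Then there is a probability vector $\nu$ with $0<\nu(n)\le N^{-1/2}$ such that, for every $p$,*
$$\int u_\nu\,h(u_p/u_\nu)\,d\mu\le\beta\,D(p\|\nu),\qquad\text{where }\ \beta=\frac{2\log(1+H)}{\log N}.$$

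*Proof.* Let $\nu$ maximize
$$\Phi(p)=\int(u_p\log u_p-u_p)\,d\mu-\beta\sum_np(n)\log p(n)$$
over the simplex. The first term has bounded derivatives, while $-x\log x$ has infinite slope at $0$. Hence all $\nu(n)$ are positive. By the Lagrange condition,
$$\int w_n\log u_\nu\,d\mu-\beta\log\nu(n)\quad\text{does not depend on }n.\tag{7}$$
The integral in (7) lies in $[0,\log(1+H)]$. So all ratios $\nu(n)/\nu(n')$ are at most $N^{1/2}$, and therefore $\nu(n)\le N^{-1/2}$.

A direct expansion gives
$$\Phi(p)-\Phi(\nu)=\int u_\nu h(u_p/u_\nu)\,d\mu-\beta D(p\|\nu)+\sum_n\big(p(n)-\nu(n)\big)\Big(\int w_n\log u_\nu\,d\mu-\beta\log\nu(n)\Big).$$
The last sum vanishes by (7), and the left side is at most $0$. ∎

## 4. Proof of Theorem 1

### Step 1. The random selection

Divide $\mathbb N$ into consecutive intervals $\Lambda_1,\Lambda_2,\dots$ of lengths
$$N_j=\lceil\exp(1000\,j^24^j)\rceil.$$
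We will select $K_j$ indices from $\Lambda_j$. For $n\in\Lambda_j$, let $g_n=f_n\mathbf 1_{\{|f_n|\le K_j^2\}}$. Then
$$\|f_n-g_n\|_1\le K_j^{-2}.\tag{8}$$
Apply Lemma 5 to $w_n=g_n^2$, $n\in\Lambda_j$, with $H=K_j^4$. It gives a distribution $\nu_j$, a function $u_j=u_{\nu_j}$ and a constant $\beta_j$ with
$$u_j\ge1,\qquad\int u_j\,d\mu\le2,\qquad\beta_j\le j^{-2}2^{-j}.\tag{9}$$

Fix $J$. A *slot in block $j$* is a pair $s=(j,k)$ with $j\le J$ and $1\le k\le K_j$. Choose indices $X_s$ independently, with law $\nu_j$ for the slots in block $j$. The symbols $\mathbb P$ and $\mathbb E$ refer only to this finite random choice $X=(X_s)$.

Order the slots by the value of $X_s$, breaking ties by a fixed rule, and denote this random order by $\prec$. Earlier blocks always precede later ones. Define
$$A=A(X)=\max_{\|a\|_2=1}\Big\|\max_s\Big|\sum_{s'\preceq s}a_{s'}f_{X_{s'}}\Big|\Big\|_{L^1(\mu)}.$$
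We will show that, with positive probability, the $X_s$ are distinct and $A\le C$.

Fix a maximizer $a=a(X)$ for each outcome. For $s$ in block $j$, round $a_s$ towards zero to a multiple $b_s$ of $K_j^{-2}$. Then
$$\sum_sb_s^2\le1,\qquad\sum_s|a_s-b_s|\le\sum_jK_j^{-1}\le1.\tag{10}$$
Let $c_j$ be the sum of $b_s^2$ over block $j$.

### Step 2. Revealing the extremal series

Give a slot $s$ in block $j$ the weight $2^{-j}b_s^2$. List the slots with $b_s\ne0$ as $s_1,\dots,s_m$ in order of nonincreasing weight, breaking ties by a fixed rule. Let $j_t$ be the block of $s_t$, and write
$$b_t=b_{s_t},\qquad\gamma_t=2^{-j_t}b_t^2,\qquad Y_t=X_{s_t}.$$
Let $e_t$ be the sum of $b_s^2$ over the slots $s\prec s_t$ in block $j_t$. The *label* of the $t$-th term is
$$L_t=(s_t,\ b_t,\ c_1,\dots,c_{j_t-1},\ e_t).$$
For $t>m$, give $L_t$ and $Y_t$ a dummy value and put $\gamma_t=0$. Sums over $t$ run over $t\le m$ unless indicated otherwise.

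Each $c_i$ is a multiple of $K_i^{-4}$ in $[0,1]$, and $e_t$ is a multiple of $K_{j_t}^{-4}$ in $[0,1]$. Hence the number of possible labels with a slot in block $j$ is at most
$$K_j\cdot2K_j^2\cdot\prod_{i\le j}(K_i^4+1)\le K_j^{14}.$$
Put $\pi(L)=K_j^{-15}$ for each such label $L$. Then $\sum_L\pi(L)\le1$.

Let $\mathcal G_t$ be generated by $L_1,Y_1,\dots,L_{t-1},Y_{t-1},L_t$. On the event $\{t\le m\}\in\mathcal G_t$, let $p_t$ be the conditional law of $Y_t$ given $\mathcal G_t$, and let $D_t=D(p_t\|\nu_{j_t})$. We claim that
$$\mathbb E\sum_t\gamma_tD_t\le13.\tag{11}$$

Let $q_t$ be the conditional probability of the observed value of $L_t$, given $L_1,Y_1,\dots,L_{t-1},Y_{t-1}$. For $t\le m$, the observed history $(L_1,Y_1,\dots,L_t,Y_t)$ specifies the values of $X$ in $t$ distinct slots. Its probability therefore satisfies
$$\prod_{r\le t}q_r\,p_r(Y_r)\le\prod_{r\le t}\nu_{j_r}(Y_r).$$
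Thus all partial sums of the sequence $\log\big(q_tp_t(Y_t)/\nu_{j_t}(Y_t)\big)$ are nonpositive. Since $\gamma_t$ is nonnegative and nonincreasing, summation by parts gives, for every outcome,
$$\sum_t\gamma_t\log\frac{p_t(Y_t)}{\nu_{j_t}(Y_t)}\le\sum_t\gamma_t\log\frac1{q_t}\le\sum_t\gamma_t\log\frac1{\pi(L_t)}+\sum_t\gamma_t\frac{\pi(L_t)}{q_t}.$$

The weight $\gamma_t$ is $\mathcal G_t$-measurable, so the left side has expectation $\mathbb E\sum\gamma_tD_t$. The first sum on the right equals $15\log2\cdot\sum b_t^2$, which is at most $11$.

For the second sum, use $\gamma_t\le\gamma_{t-1}$, with $\gamma_0=1$. Given $L_1,Y_1,\dots,L_{t-1},Y_{t-1}$, the weight $\gamma_{t-1}$ is determined, and $\mathbf 1_{\{t\le m\}}\pi(L_t)/q_t$ has conditional expectation at most $\sum_L\pi(L)\le1$. So the second sum has expectation at most $\mathbb E\sum_{t\ge0}\gamma_t\le2$. This proves (11).

### Step 3. Most terms are unpredictable

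Call $t$ *bad* if $p_t(Y_t)>N_{j_t}^{-1/4}$, and *good* otherwise. If $t$ is bad and $j=j_t$, the bound $\nu_j\le N_j^{-1/2}$ gives
$$\log\frac{p_t(Y_t)}{\nu_j(Y_t)}\ge\frac14\log N_j.$$
For any probability vectors $p,\nu$ we have $\sum p\log^+(\nu/p)\le1$, and hence $\sum p\log^+(p/\nu)\le D(p\|\nu)+1$. It follows that
$$\mathbb P(t\text{ is bad}\mid\mathcal G_t)\le\frac{4(D_t+1)}{\log N_{j_t}}\le\frac{4}{1000}\,2^{-j_t}(D_t+1).$$
By (11),
$$\mathbb E\sum_{t\text{ bad}}b_t^2\le\frac{56}{1000},\qquad\text{so}\qquad\mathbb P\Big(\sum_{t\text{ bad}}b_t^2>\frac14\Big)<\frac14.\tag{12}$$

For $\omega\in\Omega$, put
$$y_t(\omega)=b_t\,g_{Y_t}(\omega)\,\mathbf 1_{\{t\text{ good}\}}.$$
With $j=j_t$, we have
$$\mathbb E_ty_t=b_t\sum_{n:\ p_t(n)\le N_j^{-1/4}}p_t(n)\,g_n.$$
If $g_n$ is replaced by $f_n$, orthogonality bounds the $L^2(\mu)$ norm of the last sum by $N_j^{-1/8}\le K_j^{-2}$. This is the only use of orthogonality. Together with (8), it gives, for every outcome,
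$$\sum_t\|\mathbb E_ty_t\|_{L^1(\mu)}\le\sum_jK_j\cdot2K_j^{-2}\le2.\tag{13}$$

### Step 4. The martingale part

Fix $\omega$. We apply Lemma 4 to $y_t(\omega)$. With $j=j_t$, take
$$\alpha_t=\sum_{i<j}c_iu_i(\omega)+e_tu_j(\omega),\qquad\ell_t=b_t^2u_j(\omega),\qquad\rho_t=\frac{u_{p_t}(\omega)}{u_j(\omega)},$$
where $u_{p_t}=1+\sum_np_t(n)g_n^2$. For $t>m$, set these quantities and $y_t$ equal to zero.

The label was chosen so that $\alpha_t$ and $\ell_t$ are $\mathcal G_t$-measurable. The ratio $\rho_t$ is $\mathcal G_t$-measurable as well, and
$$\mathbb E_ty_t^2\le b_t^2u_{p_t}=\rho_t\ell_t.$$
The intervals $I_t$ partition $(0,T]$, where $T=\sum_ic_iu_i(\omega)$, and they appear from left to right in the order $\prec$. So the maximal function in Lemma 4 is exactly
$$M(\omega)=\max_s\Big|\sum_{t:\ s_t\preceq s}\widehat{y_t}(\omega)\Big|.$$

By (9), $\int T\,d\mu\le2$. Next we compare $\psi$ with $h$. If $\rho\le4$, then $\psi(\rho)\le8$. If $\rho>4$, then $2^{i(\rho)}<2\log_2\rho$ and $\rho\log\rho\le Ch(\rho)$. Moreover $\rho_t\le1+K_j^4\le K_{j+3}$, so $i(\rho_t)\le j+3$. Hence
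$$\psi(\rho_t)\le8+Cj^2h(\rho_t).$$
Lemma 5 and (9) now give
$$\int\ell_t\psi(\rho_t)\,d\mu\le16b_t^2+Cb_t^2j^2\beta_jD_t\le16b_t^2+C\gamma_tD_t.$$
Integrate the conclusion of Lemma 4 over $\omega$ and use (11). We obtain $(\mathbb P\otimes\mu)(M>\lambda)\le C\lambda^{-2}$ for all $\lambda>0$. Therefore
$$\mathbb E\int M\,d\mu\le C_0\tag{14}$$
for an absolute constant $C_0$.

### Step 5. Conclusion

In the extremal series, first replace $a$ by $b$. Then write
$$b_tf_{Y_t}=b_tf_{Y_t}\mathbf 1_{\{t\text{ bad}\}}+b_t(f_{Y_t}-g_{Y_t})\mathbf 1_{\{t\text{ good}\}}+\mathbb E_ty_t+\widehat{y_t}.$$
The bad terms form a series in the selected system, so the definition of $A$ applies to them. By (10), (8) and (13),
$$A\le A\Big(\sum_{t\text{ bad}}b_t^2\Big)^{1/2}+4+\int M\,d\mu.\tag{15}$$

The probability that two of the $X_s$ coincide is at most $\sum_jK_j^2N_j^{-1/2}<1/4$. By (12) and (14), there is therefore an outcome in which the $X_s$ are distinct, $\sum_{t\text{ bad}}b_t^2\le1/4$, and $\int M\,d\mu\le4C_0$. Since $A$ is finite, (15) gives $A\le8+8C_0$ for this outcome.

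We have shown that for every $J$ there are sets $S_j\subset\Lambda_j$, $j\le J$, with $|S_j|=K_j$, whose union satisfies (1) with constant $8+8C_0$. This property passes from $(S_1,\dots,S_J)$ to its initial segments, and there are finitely many choices for each $S_j$. König's lemma gives an infinite sequence $(S_j)$ all of whose initial segments have the property.

Enumerate $\bigcup S_j$ as $n_1<n_2<\cdots$. Then (1) follows by monotone convergence. Applying (1) to the tails of a square-summable series shows that its partial sums are Cauchy almost everywhere.

Finally, suppose $K_{j-1}<k\le K_j$. Then $2^j<2\log_2k$, and
$$n_k\le N_1+\dots+N_j\le jN_j\le\exp\big(C(\log k)^2(\log\log k)^2\big).$$
This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We use the method of counting colourings that Lewko [10] applied to Kolmogorov's rearrangement problem. Here the number of colours is a power of $N$, which permits a union bound over sparse subsets.

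**Lemma 6.** *Let $d\ge1$, $L=2^d$ and $\eta=1/(8L^2)$. Let $v_1,\dots,v_L$ be an ordering of $\mathbb F_2^d$. For all large $N=2^n$ there is an ordering of $\mathbb F_2^n$ with the following property. Every subset of size at least $N^{1-\eta}$ contains $\phi(v_1),\dots,\phi(v_L)$, in this order, for some affine injection $\phi:\mathbb F_2^d\to\mathbb F_2^n$.*

*Proof.* We need two known facts, and include their short proofs.

(a) *Szemerédi's cube lemma: a subset of $\mathbb F_2^n$ of density $\delta\ge2N^{-1/L}$ contains an affine $d$-dimensional subspace.*

By $d$ applications of Cauchy–Schwarz, a random affine map $\mathbb F_2^d\to\mathbb F_2^n$ has its image in the set with probability at least $\delta^L\ge2^L/N$. It fails to be injective with probability less than $L/N$.

(b) *A Sauer–Shelah lemma for lists (see [5, 10]).* Let $\mathcal F\subset\{1,\dots,P\}^S$. A *list system* is a family $(Q_x)_{x\in Z}$, where $Z\subset S$ and each $Q_x$ is a set of $L$ colours. It is *shattered* if every element of $\prod_{x\in Z}Q_x$ extends to a member of $\mathcal F$. If $\operatorname{sh}(\mathcal F)$ is the number of shattered list systems, then
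$$|\mathcal F|\le L^{|S|}\operatorname{sh}(\mathcal F).$$

This is clear for $S=\emptyset$. Otherwise fix $x\in S$. Let $\mathcal F'$ be the set of restrictions of members of $\mathcal F$ to $S\setminus\{x\}$. For a set $Q$ of $L$ colours, let $\mathcal F_Q$ consist of the restrictions that can be extended by every colour in $Q$. Since $k\le L+\binom kL$ for every $k\ge0$, we have
$$|\mathcal F|\le L|\mathcal F'|+\sum_Q|\mathcal F_Q|.$$
Also $\operatorname{sh}(\mathcal F)\ge\operatorname{sh}(\mathcal F')+\sum_Q\operatorname{sh}(\mathcal F_Q)$. Induction on $|S|$ proves (b).

Now put $P=\lceil N^{2\eta}\rceil$ and $s=\lceil N^{1-\eta}\rceil$, and fix $S\subset\mathbb F_2^n$ of size $s$. Let $\mathcal F$ be the set of $P$-colourings of $S$ for which no affine injection $\phi$ into $S$ gives $\phi(v_1),\dots,\phi(v_L)$ strictly increasing colours.

In a shattered list system, the points that share a given list contain no affine $d$-dimensional subspace. Otherwise we could colour that subspace in the forbidden way. By (a), every shattered list system has
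$$|Z|\le z:=2P^LN^{1-1/L}=O_L\big(N^{1-3/(4L)}\big).$$
Since $z\log N=o(s)$, we get $\operatorname{sh}(\mathcal F)\le(1+sP^L)^z\le2^s$ for large $N$. By (b), $|\mathcal F|\le(2L)^s$.

Colour $\mathbb F_2^n$ uniformly at random. The probability that the restriction to some $S$ of size $s$ lies in the corresponding family $\mathcal F$ is at most
$$\binom Ns\Big(\frac{2L}P\Big)^s\le(2eLN^{-\eta})^s<1.$$
Choose a colouring for which this does not happen, and order the points by colour, breaking ties arbitrarily. ∎

*Proof of Theorem 2.* We may assume $R_k\ge k$. Index the Walsh functions $w_v$ by $v\in\bigcup_n\mathbb F_2^n$.

Ul'yanov [15] proved that some rearranged Walsh series with square-summable coefficients diverges a.e. Taking finite pieces of its tails, we find $\delta>0$ with the following property. For each $m$ there are an ordering $v_1,\dots,v_L$ of some $\mathbb F_2^d$ and coefficients $b_1,\dots,b_L$ such that
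$$\|b\|_2\le2^{-m},\qquad\mu\Big(\max_{r\le L}\Big|\sum_{i\le r}b_iw_{v_i}\Big|>\delta\Big)\ge\frac12.\tag{16}$$
Replacing each $v_i$ by $\phi(v_i)$, for an affine injection $\phi$, preserves (16). Indeed, a translation multiplies all terms by a common function of modulus one, and a linear injection preserves the joint distribution of the characters.

We build the rearrangement in stages. Suppose that the first $N'$ Walsh functions have been placed before stage $m$. Take the ordering in (16) and the corresponding $\eta$ from Lemma 6. Choose a large $k=k_m\ge m$ with $R_k\le k^{1+\eta/2}$, and let $N=2^n\in[R_k,2R_k)$. If $k$ is large enough, then Lemma 6 applies and $k-N'\ge N^{1-\eta}$. Append the unused elements of $\mathbb F_2^n$ in the order given by Lemma 6.

Suppose that a subsystem satisfies $n_k\le R_k$ for all large $k$. For every large $m$, it contains at least $k_m-N'\ge N^{1-\eta}$ functions from stage $m$. It therefore contains a correctly ordered affine copy of the system in (16).

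Give these copies the corresponding coefficients, and give all other functions coefficient zero. The resulting coefficients are square-summable. On a set of measure at least $1/2$, infinitely many stages contain a partial sum of modulus greater than $\delta$. The series diverges on that set. ∎

## 6. Proof of Theorem 3

We use a variant of Steps 2 and 3 of Section 4. By Stechkin's theorem (see [9]), an ONS satisfying $\|\sum a_k\varphi_k\|_r\le A\|a\|_2$ for some $r>2$ and $A<\infty$ is a convergence system. So it suffices to find a subsystem with such an estimate.

Let $B=\sup_n\|f_n\|_q$ and $\eta=\varepsilon/(1+\varepsilon)$. In this section, $\Lambda_j=\{n:2^j\le n<2^{j+1}\}$ and $\delta_j=2^{-\eta j}$. Define $r\in(2,q)$ by
$$\frac1r=\frac{1-\eta/4}2+\frac{\eta/4}q.$$
Hölder's inequality and the trivial bound in $L^q$ give
$$\Big\|\sum_{n\in\Lambda_j}c_nf_n\Big\|_r\le B\,2^{\eta j/8}\|c\|_2.\tag{17}$$

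**The selection.** For $j_0\le j\le J$, put each $n\in\Lambda_j$ into a set $S$ independently with probability $\delta_j$. Below, $o(1)$ refers to $j_0\to\infty$ and is uniform in $J$. By Chebyshev's inequality, with probability $1-o(1)$,
$$|S\cap\Lambda_j|\ge2^{(1-\eta)j-1}\qquad(j_0\le j\le J).\tag{18}$$

Let $A$ be the maximum of $\|\sum a_nf_n\|_r$ over unit vectors $a$ supported on $S$, and fix a maximizer $a$. If $S$ is empty, put $A=0$ and $a=0$. For $n\in\Lambda_j$, round $a_n$ towards zero to an element $b_n$ of $\{0\}\cup\{\pm2^{-i}:0\le i\le j\}$. The coefficients rounded to zero have total square at most $\sum_{j\ge j_0}2^{-j}$. Hence $\mathbb E\|b\|_2^2\ge1/4-o(1)$.

**The entropy count.** A *trial* is a pair $(n,v)$ with $n\in\Lambda_j$ and $v=\pm2^{-i}$, where $j_0\le j\le J$ and $0\le i\le j$. Its weight is $v^2/j$. List all trials $(n_t,v_t)$ in a fixed order of nonincreasing weight $\gamma_t$, and let $j_t$ be the block of $n_t$. Put
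$$\xi_t=\mathbf 1_{\{b_{n_t}=v_t\}},\qquad p_t=\mathbb P(\xi_t=1\mid\xi_1,\dots,\xi_{t-1}).$$
Then $\mathbb E\sum v_t^2p_t=\mathbb E\|b\|_2^2\le1$.

Trials with $\xi_t=1$ involve distinct elements of $S$. So the probability of the observed history $\xi_1,\dots,\xi_t$ is at most $\prod_{l\le t}\delta_{j_l}^{\xi_l}$. Take logarithms, sum by parts as in Step 2, and take expectations. Using $-(1-p)\log_2(1-p)\le2p$, we get
$$\mathbb E\sum_t\gamma_tp_t\log_2(p_t/\delta_{j_t})\le2\,\mathbb E\sum_t\gamma_tp_t\le2/j_0.\tag{19}$$

Call $t$ *good* if $p_t\le\delta_{j_t}^{1/2}$, and put $G=\sum_{t\text{ good}}v_t^2\xi_t\in[0,1]$. If $t$ is not good, then $\log_2(p_t/\delta_{j_t})\ge\eta j_t/2$. For good $t$ we use
$$p_t\log_2(p_t/\delta_{j_t})\ge p_t\log_2p_t\ge-2j_tp_t-4^{-j_t}.$$
Since $\sum_t4^{-j_t}=o(1)$, (19) yields
$$\frac\eta2\big(\mathbb E\|b\|_2^2-\mathbb EG\big)-2\,\mathbb EG\le o(1).$$
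For large $j_0$, it follows that $\mathbb EG\ge\eta/25$. Hence $\mathbb P(G\ge\eta/50)\ge\eta/50$.

**The good part.** Write
$$F=\sum_{t\text{ good}}v_t\xi_tf_{n_t}=\sum_{t\text{ good}}v_t(\xi_t-p_t)f_{n_t}+\sum_{t\text{ good}}v_tp_tf_{n_t}.$$
The first sum on the right is a martingale sum. By (2), its expected squared $L^r$ norm is at most $(r-1)B^2$.

Each $n\in\Lambda_j$ occurs in $2(j+1)$ trials. By Cauchy–Schwarz, the coefficient vector of the second sum on $\Lambda_j$ has expected squared $\ell^2$ norm at most $2(j+1)\delta_j^{1/2}$. By (17), the second sum has expected $L^r$ norm at most $B\sum_j\sqrt{2(j+1)}\,2^{-\eta j/8}$. Thus $\mathbb E\|F\|_r\le C_1$, where $C_1$ depends only on $\varepsilon$, $q$ and $B$.

**Conclusion.** Since $(a_n-b_n)^2\le a_n^2-b_n^2$, the coefficient vector of $\sum a_nf_n-F$ has squared norm at most $1-G$. It is supported on $S$. Therefore $A\le\|F\|_r+A\sqrt{1-G}$, which gives $AG\le2\|F\|_r$.

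Fix $j_0$ large. For every $J\ge j_0$ there is then an outcome satisfying (18), $G\ge\eta/50$ and $\|F\|_r\le200C_1/\eta$. For this outcome, $A$ is bounded independently of $J$. König's lemma gives an infinite set $S$ with the same $L^r$ bound that satisfies (18) for all $j\ge j_0$. Its $k$-th element is $O(k^{1/(1-\eta)})=O(k^{1+\varepsilon})$. ∎
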